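\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Weak-type of tame operators]{The weak-type $(1,1)$ of operators with tame kernels, and of hyperbolic systems with multiple characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Non-degenerate Fourier integral operators of order $-(n-1)/2$ on $\R^n$ map the Hardy space to $L^1$ (Seeger--Sogge--Stein) and are of weak-type $(1,1)$ (Tao). We prove both statements for every operator which gains $(n-1)/2$ derivatives in $L^2$ and whose kernel is built from subanalytic functions by integration and differentiation. No canonical relation is needed. We deduce that every strongly hyperbolic system with constant coefficients loses at most $(n-1)|1/p-1/2|$ derivatives in $L^p$, with a weak-type endpoint, whatever its multiplicities. For symmetric systems with smooth coefficients this is false: the trivial loss $n|1/p-1/2|$ is optimal.
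\end{abstract}

\maketitle

\section{Introduction}

We study the loss of derivatives that occurs when an operator which behaves well on $L^2(\R^n)$, $n\ge2$, acts on $L^p$, especially at $p=1$. Write $\jb D:=(1-\Delta)^{1/2}$. An operator $T$ with compactly supported kernel has \emph{order $m$} if
\begin{equation}\label{order}
\|Tf\|_{W^{r,2}}\le C\|f\|_{W^{r+m,2}}
\end{equation}
for all $|r|\le r_0$, where $r_0$ is a sufficiently large constant depending on $n$ and $m$. By Sobolev embedding, $T$ then maps $W^{m+n|1/p-1/2|,p}$ to $L^p$ for $1<p<\infty$. We call this the trivial estimate.

For waves one expects $n-1$ in place of $n$. For the model multiplier $e^{i|\xi|}$ this is due to Miyachi \cite{mi} and Peral \cite{pe}. Seeger, Sogge and Stein \cite{sss} proved it for Fourier integral operators $\int e^{i\Phi(x,\xi)}a(x,\xi)\hat f(\xi)\,d\xi$ with smooth phase and $\det\nabla_x\nabla_\xi\Phi\ne0$, by showing that those of order $-(n-1)/2$ map the Hardy space to $L^1$. Tao \cite{tao} showed that the latter are also of weak-type $(1,1)$. These orders are sharp \cite{sss,cr}. See \cite{ruz} for a survey, and \cite{wy} for a recent weak-type estimate on a Lie group.

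These theorems apply to a hyperbolic system
\begin{equation}\label{system}
\partial_tu+\sum_{j=1}^nA_j\partial_ju+Bu=0,\qquad u(0)=f,
\end{equation}
when the eigenvalues of $A(\xi):=\sum A_j\xi_j$ have constant multiplicity. This hypothesis fails for crystal optics, anisotropic elasticity and magnetohydrodynamics. Where eigenvalues cross, the phases need not be smooth, the amplitudes may be discontinuous, and conical refraction creates new singularities. For constant coefficients, Brenner \cite{b1} showed that a symmetric system is well posed in $L^p$, $p\ne2$, only if the $A_j$ commute, and he gave lower bounds for the loss in \cite{b2}. Liess \cite{li} proved decay estimates for crystal optics. Kamotski and Ruzhansky \cite{kr} obtained the loss $(n-1)|1/p-1/2|$ for smoothly diagonalizable systems whose eigenvalues cross with finite order. To our knowledge the correct loss for general symmetric systems was not known, even with constant coefficients and away from the endpoint.

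We shall replace smoothness and non-degeneracy by a finiteness condition. A set is \emph{subanalytic} (always in the global sense) if it is a projection of a set defined by finitely many equations and inequalities between polynomials and restricted analytic functions. The latter are functions analytic near a compact box and set to zero outside it. A function is subanalytic if its graph is. It is \emph{constructible} if it is a polynomial in subanalytic functions and logarithms of positive subanalytic functions. A family of distributions $K_y$ on $\R^n$, indexed by a subanalytic set $Y$, is \emph{tame} if it is a finite sum
\[
K_y=\sum_\alpha\partial_x^\alpha v_\alpha(\cdot,y),
\]
with each $v_\alpha$ constructible on $\R^n\times Y$ and locally integrable in $x$ for every $y$. Let $h^1$ denote the local Hardy space.

\begin{theorem}\label{main}
Let $T$ have compactly supported kernel and rational order $m$, and suppose that the family $T\delta_y$, $y\in\R^n$, is tame. Put $s:=m+(n-1)/2$.
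\begin{itemize}
\item[(i)] $\jb D^{-s}T$ is of weak-type $(1,1)$.
\item[(ii)] $T\jb D^{-s}$ maps $h^1$ to $L^1$, and $T$ maps $W^{m+(n-1)(1/p-1/2),p}$ to $L^p$ for $1<p\le2$.
\end{itemize}
\end{theorem}

Dual estimates for $p>2$ follow when $T^*$ is tame. By Lemma \ref{osc} below, the theorem covers Fourier integral operators with analytic phase and homogeneous subanalytic amplitude, however degenerate $\nabla_x\nabla_\xi\Phi$ may be, with $m$ their actual $L^2$ order. It also covers localized multipliers $e^{i\phi(\xi)}b(\xi)$ with $\phi$ any real subanalytic function homogeneous of degree one, and $b$ any bounded subanalytic function homogeneous of degree zero. The case $\phi=|\xi|$ shows that the exponents cannot be lowered.

A system \eqref{system} with constant $N\times N$ matrices $A_j$ is \emph{strongly hyperbolic} if $A(\xi)$ is diagonalizable, with real eigenvalues and uniformly bounded spectral projections. This is automatic for Hermitian $A_j$.

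\begin{theorem}\label{systems}
Let \eqref{system} be strongly hyperbolic with constant $A_j$, and let $B=B(t)$ be locally integrable. Then for each $t>0$ and $1<p<\infty$,
\begin{gather*}
\|u(t)\|_{L^{1,\infty}}\le C\|\jb D^{\frac{n-1}2}f\|_{L^1},\qquad
\|u(t)\|_{h^1}\le C\|\jb D^{\frac{n-1}2}f\|_{h^1},\\
\|u(t)\|_{L^p}\le C_p\|f\|_{W^{(n-1)|1/p-1/2|,p}}.
\end{gather*}
For Hermitian $A_j$ of norm at most one, the constants depend only on $n$, $N$, $p$, $t$ and $\int_0^t|B|$.
\end{theorem}

Smoothness of the coefficients is no substitute for tameness.

\begin{theorem}\label{counter}
There are smooth real symmetric $2\times2$ matrices $A_j(x_n)$, constant for large $|x_n|$, such that the following holds for \eqref{system} with $B=0$ and every $t>0$. For $1<p<\infty$, the estimate $\|u(t)\|_{L^p}\le C\|f\|_{W^{s,p}}$ fails whenever $0\le s<n|1/p-1/2|$. The estimate $\|u(t)\|_{L^{1,\infty}}\le C\|\jb D^sf\|_{L^1}$ fails whenever $0\le s<n/2$. In both cases it fails for data supported in a fixed ball.
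\end{theorem}

Before the proofs we describe the idea behind Theorem \ref{main}(i). Take $m=-(n-1)/2$, write $x=(x',x_n)$, and consider the model kernel
\[
T\delta_y(x)=\text{p.v.}\ \frac{c(x')}{x_n-\theta(x')}.
\]
On each vertical line this is the Hilbert transform of a point mass of size comparable to $|c(x')|$. The kernel is thus a singular integral applied to a measure of mass about $\|c\|_1$, while \eqref{order} gives a bound for $\|c\|_2$. A factorization of this kind is the main idea of \cite{tao}, where the measure is found by stationary phase.

For a general tame kernel, stationary phase is unavailable. What survives is that each vertical line carries boundedly many singular points, and that near each of them the normalized finite differences change monotonicity boundedly often as the scale varies. Summation by parts in the scale then produces the measure (Section \ref{line-sec}). Its mass on a line is controlled by the \emph{worst} scale for that line, whereas \eqref{order} controls one scale at a time. In Section \ref{scale-sec} we show that a nearly worst scale can be chosen as a subanalytic function of $x'$. Such a function cannot spread over many dyadic scales, and the gap between $L^2$ and $L^1$ pays for the spreading that remains.

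Sections \ref{weak-sec} and \ref{hardy-sec} prove Theorem \ref{main}, and Sections \ref{systems-sec} and \ref{counter-sec} prove the other two theorems. The use of o-minimality to count changes of monotonicity in oscillatory integrals goes back at least to \cite{bgzz}.

\section{Notation and preliminaries}

We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$ and $\Delta_hv(t)=v(t+h)-v(t)$. Constants in $\lesssim$ and $O(\cdot)$ may depend on the family under consideration, but not on its parameters. A \emph{cutoff} is a compactly supported semialgebraic function with as many continuous derivatives as we need. The Besov space $B^\sigma=B^\sigma_{2,\infty}$ is normed by
\[
\|u\|_{B^\sigma}^2=\sup_{k\ge0}2^{2k\sigma}\int_{2^k\le\jb\xi<2^{k+1}}|\hat u|^2 .
\]
We use the following known facts.

\smallskip
(A) \emph{Integration} \cite[Theorem 1.3]{cm}, extending \cite{clr}. If $F(z,w)$ is constructible and integrable in $w$ for every $z$, then $\int F(z,w)\,dw$ is constructible.

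(B) \emph{O-minimality} \cite{dm,vdd}. Constructible functions are \emph{definable} in the o-minimal structure $\R_{\rm an,exp}$. Definable functions are closed under composition, differentiation and suprema over definable sets. Every definable family of non-empty sets has a definable selection. If $F(t,z)$ is real and definable and $J$ is fixed, then for each $z$ the $t$-line splits into $O(1)$ points and intervals such that, on each interval, $F$ is $C^J$ and each derivative of order at most $J$ is monotone and of one sign.

(C) \emph{Preparation} \cite{pa,lr}. Let $f_1,\dots,f_l$ be subanalytic functions of $(z,h)$, $h\in\R$. Their domain splits into finitely many subanalytic graphs $\{h=a(z)\}$ and bands $\{a(z)<h<b(z)\}$ with the following property. On each band there is a subanalytic $\theta(z)\neq h$, either identically zero or comparable to $h$, such that
\[
f_i=c_i(z)|h-\theta|^{q_i}\,U_i\bigl(\gamma(z),\ \alpha(z)|h-\theta|^{-1/p},\ \beta(z)|h-\theta|^{1/p}\bigr).
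\]
Here $q_i\in\mathbb Q$, $p\in\mathbb N$, the functions $c_i,\alpha,\beta$ and the vector $\gamma$ are subanalytic, the arguments of $U_i$ are bounded, and $U_i$ is analytic and non-zero near the closure of their range.

(D) \emph{Curve selection} \cite{bm}. Every point in the closure of a subanalytic set is the endpoint of an analytic arc which otherwise lies in the set.
\smallskip

Our first lemma is a form of the Herglotz--Petrovsky plane wave formula (cf. \cite{abg}).

\begin{lemma}\label{osc}
Let $\Omega$ be a Euclidean unit sphere, $q>0$ a rational number and $k>q$ an integer. Let $\Phi(x,y,\omega)$ (real) and $b(x,y,\omega)$ be subanalytic, with $b$ supported in a fixed ball in $x$. Suppose that near this ball $b$ and $\nabla_x\Phi$ are bounded in $C^k_x$, and $|\nabla_x\Phi|\gtrsim1$. Then
\[
K_y(x)=\int_\Omega\int_0^\infty e^{i\rho\Phi(x,y,\omega)}b(x,y,\omega)\rho^{q-1}\,d\rho\,d\omega
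\]
is a tame family.
\end{lemma}

\begin{proof}
The operator $-i|\nabla_x\Phi|^{-2}\nabla_x\Phi\cdot\nabla_x$ multiplies $e^{i\rho\Phi}$ by $\rho$. Hence $be^{i\rho\Phi}=\rho^{-k}\sum_{|\alpha|\le k}\partial_x^\alpha(b_\alpha e^{i\rho\Phi})$ with bounded subanalytic $b_\alpha$. Write $1=(1-e^{-\rho})^k+(1-(1-e^{-\rho})^k)$, and use this identity on the first term only. Since $(1-e^{-\rho})/\rho=\int_0^1e^{-\rho\tau}d\tau$,
\[
\int_0^\infty e^{i\rho\Phi}\Bigl(\frac{1-e^{-\rho}}\rho\Bigr)^k\rho^{q-1}d\rho=\Gamma(q)\int_{[0,1]^k}(\tau_1+\dots+\tau_k-i\Phi)^{-q}\,d\tau,
\]
and the last integral converges absolutely. The second term gives a linear combination of $(j-i\Phi)^{-q}$, $1\le j\le k$. Now apply (A).
\end{proof}

Let $G_k$ be the standard fundamental solution of $(-\Delta)^k$, a multiple of $|x|^{2k-n}$ or of $|x|^{2k-n}\log|x|$. Let $K_y$ be tame and supported in a fixed ball, and let $\zeta$ be a cutoff equal to one near that ball. For large $k$,
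\begin{equation}\label{potential}
G_k*K_y(x)=\sum_\alpha(-1)^{|\alpha|}\int v_\alpha(w,y)\,\partial_w^\alpha\bigl[\zeta(w)G_k(x-w)\bigr]\,dw .
\end{equation}
This function is continuous in $x$, and constructible in $(x,y)$ by (A).

\section{Factorization on a line}\label{line-sec}

We show that a tame H\"older function of one variable has one more derivative than expected, in the sense that on each half-line in frequency this derivative agrees with a finite measure.

\begin{proposition}\label{line}
Let $a>0$ be rational and $J>a+1$ an integer. Let $v(t,z)$ be constructible, and continuous and compactly supported in $t\in\R$. Suppose that for some $z$ we have $\|\Delta_h^Jv(\cdot,z)\|_\infty\le Mh^a$ for all $h>0$. Then
\[
\Bigl|\int|\rho|^{a+1}\hat v(\rho,z)\overline{\hat\varphi(\rho)}\,d\rho\Bigr|\lesssim M\|\varphi\|_\infty
\]
whenever $\hat\varphi$ belongs to $C_c^\infty(0,\infty)$ or to $C_c^\infty(-\infty,0)$.
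\end{proposition}

\begin{proof}
We may take $v$ real and $\rho>0$, and we suppress $z$. By (B) there are $O(1)$ points $\theta_i$ off which $v^{(J)}$ is monotone and of one sign. Let $d=d(t)$ be the distance from $t$ to these points. On one of the intervals $(t-d,t)$, $(t,t+d)$ we have $|v^{(J)}|\ge|v^{(J)}(t)|$. Taking a $J$-th difference of step $d/2J$ inside that interval gives
\begin{equation}\label{deriv}
|v^{(J)}(t)|\lesssim d^{-J}\|\Delta^J_{d/2J}v\|_\infty\lesssim Md^{a-J}.
\end{equation}
We use this when $d(t)>2Jh$, and the hypothesis otherwise, to get
\[
|\Delta_h^Jv(t)|\lesssim Mh^a(1+d(t)/h)^{a-J}.
\]
Let $I_i$ be the interval of points nearest to $\theta_i$, and put
\[
w_{i,\tau}(h):=h^{-a}(1_{I_i}\Delta_h^Jv)(\theta_i+h\tau).
\]
Then $|w_{i,\tau}|\lesssim M\jb\tau^{a-J}$. These functions of $h$ belong to a fixed definable family, with $z$, $\tau$, $\theta_i$ and the endpoints of $I_i$ as parameters. By (B), their total variation is also $O(M\jb\tau^{a-J})$.

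Choose $\eta\in C_c^\infty(1,2)$ with $\int\eta(r)r^{-a-1}(e^{ir}-1)^J\,\frac{dr}r=1$. For $\rho>0$,
\begin{align*}
\rho^{a+1}\hat v(\rho)&=\int_0^\infty\eta(h\rho)h^{-a-1}\widehat{\Delta_h^Jv}(\rho)\,\frac{dh}h\\
&=\sum_ie^{-i\rho\theta_i}\int_\R\int_0^\infty w_{i,\tau}(h)\,\eta(h\rho)e^{-ih\rho\tau}\,\frac{dh}h\,d\tau .
\end{align*}
Set $\Psi_\tau(r):=\int_{|r|}^\infty\eta(r')e^{-ir'\tau}\,\frac{dr'}{r'}$. Integrating by parts, the inner integral equals
\[
w_{i,\tau}(0+)\Psi_\tau(0)+\int_0^\infty\Psi_\tau(h\rho)\,dw_{i,\tau}(h).
\]
The function $\Psi_\tau$ is supported in $[-2,2]$ and bounded in $C^1$, uniformly in $\tau$. So it is the Fourier transform of a function of $L^1$ norm $O(1)$, and so are its dilates. The last display is therefore the Fourier transform of a measure of mass $O(M\jb\tau^{a-J})$. This bound is integrable in $\tau$.
\end{proof}

\section{Locating the worst scale}\label{scale-sec}

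The aim of this section is the following maximal estimate. Let $X\subset\R^{n-1}$ be a ball.

\begin{proposition}\label{maximal}
Let $g(h,x',y)\ge0$ be constructible on $(0,\infty)\times X\times Y$. Suppose that
\begin{equation}\label{slow}
g(h',x',y)\lesssim g(h,x',y)\qquad\text{for }h/2\le h'\le2h,
\end{equation}
and that $\int_Xg(h,x',y)\,dx'\lesssim1$ for all $h,y$. Then for all $y$,
\[
\int_X\sup_{h>0}g(h,x',y)^{1/2}\,dx'\lesssim1 .
\]
\end{proposition}

We need three lemmas. The first is a known doubling property of analytic families (cf. \cite{fn}).

\begin{lemma}\label{doubling}
Let $\Pi$ be a compact subanalytic set and $\mathcal R\subset\mathbb C$ a closed rectangle containing a segment $I$. Let $F(\pi,\tau)$ be holomorphic near $\Pi\times\mathcal R$. Then $\sup_{\mathcal R}|F(\pi,\cdot)|\lesssim\sup_I|F(\pi,\cdot)|$ for $\pi\in\Pi$.
\end{lemma}

\begin{proof}
Both sides are subanalytic in $\pi$. If the claim fails, (D) gives an analytic arc $\pi(r)$ along which the left side is non-zero and the ratio of right to left tends to zero as $r\to0$. But $F(\pi(r),\tau)=r^k(F_k(\tau)+O(r))$ with $F_k$ holomorphic and not identically zero. The ratio thus tends to $\sup_I|F_k|/\sup_{\mathcal R}|F_k|>0$, a contradiction.
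\end{proof}

The second lemma selects the scale. Related results on the size of constructible functions are in \cite{cm2}; we prove the form that we need.

\begin{lemma}\label{witness}
There are finitely many positive subanalytic functions $H_l(z)$ of $z=(x',y,h_0)$, $0<h_0<1$, such that
\[
\sup_{h_0\le h\le1/h_0}g(h,x',y)\lesssim\max_lg(H_l(z),x',y).
\]
\end{lemma}

\begin{proof}
Apply (C) on $\{h_0\le h\le1/h_0\}$ to the subanalytic functions from which $g$ is built. Include among the $H_l$ all the functions $a(z),b(z)$ defining graphs and bands, extended by $1$ where they are undefined. By \eqref{slow}, this deals with the graphs, and with the bands on which $b/a$ is bounded. The latter include all bands with $\theta\not\equiv0$.

On a band with $\theta\equiv0$, put $t=\log h$. Then $g$ is a finite sum
\[
f(t)=\sum_jc_j(z)\,t^{k_j}e^{q_jt}\,V_j\bigl(\gamma(z),\alpha(z)e^{-t/p},\beta(z)e^{t/p}\bigr),\qquad 0\le k_j\le L,
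\]
where $L\ge1$ is fixed and the $V_j$ are holomorphic near the compact closure $\mathcal K$ of the range of their arguments. As these arguments are bounded on the band, the last two are $O(e^{-(t-\log a)/p})$ and $O(e^{-(\log b-t)/p})$. Put $t_-=\log a+C_1$ and $t_+=\log b-C_1$ with $C_1$ a large constant. We may assume $t_+-t_-\ge2$. Then $f$ extends holomorphically to the strip $t_--1<\operatorname{Re}t<t_++1$. There it has the form $\sum_{k\le L}t^kF_k(t)$, where the $F_k$ have period $2\pi iP$ for a fixed integer $P$. Expanding in Fourier series,
\[
f(t)=\sum_{\nu\in\mathbb Z}\mathcal P_\nu(t)e^{\nu t/P},\qquad \mathcal P_\nu\text{ a polynomial of degree at most }L .
\]

Let $t_0\in[t_-,t_+]$. Up to a scalar factor, $f(t_0+\tau)$ has the form
\[
\sum_{j}\sum_{k\le L}c_{jk}\,\tau^ke^{q_j\tau}V_j(\gamma,\epsilon_1e^{-\tau/p},\epsilon_2e^{\tau/p}),
\]
with $|c|=1$, $(\gamma,\epsilon_1,\epsilon_2)\in\mathcal K$ and $\epsilon_1,\epsilon_2$ small. This is a compact analytic family. Lemma \ref{doubling} with $I=[-\frac12,\frac12]$, together with \eqref{slow}, gives
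\[
|f(t_0+i\tau)|\lesssim f(t_0),\qquad0\le\tau\le2\pi P(L+1).
\]
For $0\le\tau\le2\pi P$, the polynomial $w\mapsto\sum_k(t_0+w)^kF_k(t_0+i\tau)$ is therefore $O(f(t_0))$ at the $L+1$ points $w=i\tau+2\pi iPl$, $0\le l\le L$. So all its coefficients are $O(f(t_0))$. Taking Fourier coefficients in $\tau$, we obtain
\begin{equation}\label{modes}
|\mathcal P_\nu(t_0+w)|\,e^{\nu t_0/P}\lesssim f(t_0)(1+|w|)^L\qquad\text{for all }\nu,w.
\end{equation}

Now let $t_-+1\le t\le t_+-1$. By \eqref{modes} with $t_0=t_+$, the terms of $f(t)$ with $\nu>0$ sum to $O(f(t_+))$. Likewise those with $\nu<0$ sum to $O(f(t_-))$. By \eqref{modes} and Lagrange interpolation, $|\mathcal P_0(t)|\lesssim\max_lf(t_l)$, where $t_l=t_-+\frac lL(t_+-t_-)$ for $0\le l\le L$. The functions $e^{t_l}$ are constant multiples of $a^{1-l/L}b^{l/L}$, so they are subanalytic, and we add them to the $H_l$. The remaining values of $t$ are within $O(1)$ of an end of the band, and \eqref{slow} applies.
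\end{proof}

\begin{lemma}\label{levels}
Let $H(x',y)>0$ be subanalytic on a domain in which $x'$ is bounded. For each $y$ and $j\ge1$, outside a set of $x'$ of measure $O(2^{-j})$, the values of $\log H(\cdot,y)$ lie in $O(1)$ intervals of length $O(j)$.
\end{lemma}

\begin{proof}
We induct on the number of variables in $x'$; with none the claim is trivial. Apply (C) in the last variable $x_k$. The graphs are null sets. On a band, $H$ is comparable to $|c|\,|x_k-\theta|^q$, where $c$ and $\theta$ do not depend on $x_k$, and $|x_k-\theta|\lesssim1$. Discard the set where $|x_k-\theta|<2^{-j}$, and apply the induction hypothesis to $|c|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{maximal}]
By Lemma \ref{witness} and monotone convergence, it suffices to bound $\int_Xg(H,x',y)^{1/2}dx'$ for $H=H_l$, uniformly in $(y,h_0)$. Let $X_j$ be the exceptional sets of Lemma \ref{levels}, and let $X_0=X$. The sets $X_{j-1}\setminus X_j$ cover almost all of $X$. On $X_{j-1}\setminus X_j$, \eqref{slow} bounds $g(H,x',y)$ by a sum of $O(j)$ functions $g(2^k,x',y)$. By Cauchy--Schwarz this set contributes $O((j2^{-j})^{1/2})$, which is summable.
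\end{proof}

\section{The weak-type estimate}\label{weak-sec}

We now combine the last two sections. We allow arbitrary parameters, which will be needed in Section \ref{systems-sec}.

\begin{proposition}\label{factor}
Let $K_y$, $y\in Y$, be a tame family supported in a fixed ball and bounded in $B^{\sigma_0}$, with $\sigma_0$ rational. There are Fourier multipliers $S_0,\dots,S_{2n}$ with standard symbols of order $0$ such that, for every finite Borel measure $\nu$ on $Y$,
\[
\jb D^{\sigma_0+1/2}\int K_y\,d\nu(y)=\sum_{j=0}^{2n}S_j\mu_j,\qquad\sum_j\|\mu_j\|\lesssim\|\nu\|,
\]
for some finite measures $\mu_j$ on $\R^n$.
\end{proposition}

\begin{proof}
Take $k$ large, with $\sigma:=\sigma_0+2k>1/2$, and put $v(\cdot,y):=\zeta\cdot(G_k*K_y)$ as in \eqref{potential}. Then $v$ is constructible, continuous in $x$, supported in a fixed ball and bounded in $B^\sigma$. Moreover $(-\Delta)^kv=K_y+e_y$, where $e_y$ is supported in a fixed ball and bounded in $C^l$. Here $l$ is as large as we wish, by the choice of $\zeta$.

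Fix an integer $J>\sigma+1/2$. With differences taken in $x_n$, define
\[
g(h,x',y):=h^{-2\sigma-1}\int_0^h\int_\R|\Delta_r^Jv(x',x_n,y)|^2\,dx_n\,dr .
\]
This is constructible by (A). If $\tilde v$ is the Fourier transform of $v$ in $x_n$, then Plancherel's theorem shows that $g$ is comparable to
\[
h^{-2\sigma}\int\min(1,h|\rho|)^{2J}|\tilde v(x',\rho,y)|^2\,d\rho .
\]
So \eqref{slow} holds, and $\int g\,dx'\lesssim1$ because $0<\sigma<J$. By Proposition \ref{maximal}, $M(x',y):=\sup_hg^{1/2}$ is bounded in $L^1_{x'}$, uniformly in $y$.

Put $a=\sigma-1/2$. For every $i\in\mathbb Z$, Cauchy--Schwarz gives $\int_{2^i\le|\rho|<2^{i+1}}|\tilde v|\,d\rho\lesssim M2^{-ia}$. Hence
\[
\sup_{x_n}|\Delta_h^Jv|\lesssim M\sum_i\min(1,h2^i)^J2^{-ia}\lesssim Mh^a .
\]
Let $\hat\varphi\in C_c^\infty(\{\xi_n>0\})$. Apply Proposition \ref{line} on each vertical line, and integrate in $x'$ and $y$. With $v_\nu:=\int v(\cdot,y)\,d\nu(y)$ we get
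\[
\Bigl|\int\xi_n^{\sigma+1/2}\,\hat v_\nu(\xi)\,\overline{\hat\varphi(\xi)}\,d\xi\Bigr|\lesssim\|\nu\|\,\|\varphi\|_\infty .
\]
By the Hahn--Banach theorem, $\xi_n^{\sigma+1/2}\hat v_\nu$ agrees on $\{\xi_n>0\}$ with the Fourier transform of a measure of mass $O(\|\nu\|)$.

The same argument applies to each of the $2n$ linear forms $\ell_j(\xi)=\pm\xi_i$. It gives measures $\mu_j$ with $\hat\mu_j=\ell_j^{\sigma+1/2}\hat v_\nu$ on $\{\ell_j>0\}$. Choose a partition of unity $1=\sum_{j=0}^{2n}\chi_j$ by symbols of order $0$, where $\chi_0$ has compact support and, for $j\ge1$, $\ell_j\gtrsim\jb\xi$ on the support of $\chi_j$. For $j\ge1$ let $S_j$ have symbol
\[
\chi_j(\xi)\,\jb\xi^{\sigma_0+1/2}\,|\xi|^{2k}\,\ell_j(\xi)^{-\sigma-1/2}.
\]
Let $S_0$ be the identity. The remainder is
\[
\mu_0=\jb D^{\sigma_0+1/2}\int\bigl(\chi_0(D)K_y-(1-\chi_0(D))e_y\bigr)\,d\nu(y),
\]
which has $L^1$ norm $O(\|\nu\|)$.
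\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
The masses $\delta_y$ are bounded in $B^{-n/2}$. By \eqref{order} and real interpolation, $T\delta_y$ is bounded in $B^{-m-n/2}$. For a test function $f$, Proposition \ref{factor} gives $\jb D^{-s}Tf=\sum S_j\mu_j$ with $\sum\|\mu_j\|\lesssim\|f\|_1$. Convolve with an approximate identity, use the weak-type $(1,1)$ of the $S_j$ \cite{stein}, and pass to the limit by Fatou's lemma.
\end{proof}

\section{The Hardy space estimate}\label{hardy-sec}

As in \cite{sss}, we use an $L^2$ estimate on an exceptional set and an $L^1$ estimate off it. There is no canonical relation to tell us where the exceptional set lies, so we construct it from the kernel.

We may assume that the kernel of $T$ is supported in $[-1,1]^{2n}$. Let $\psi$ be a real radial cutoff supported in the unit ball, with many vanishing moments, and normalized by $\int_0^\infty\hat\psi(h\xi)^2\frac{dh}h=1$. Put $\psi_h=h^{-n}\psi(\cdot/h)$, and for $0<h\le1$ let
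\[
U_h(x,y):=h^s\,T[\psi_h(\cdot-y)](x).
\]
From \eqref{order} we have, for the bounded range of $r$ and $\beta$ used below,
\begin{equation}\label{U}
\Bigl\|\int U_h(\cdot,y)c(y)\,dy\Bigr\|_2\lesssim h^{\frac{n-1}2}\|c\|_2,\qquad
\|\partial_y^\beta U_h(\cdot,y)\|_{W^{r,2}}\lesssim h^{-\frac12-r-|\beta|}.
\end{equation}

\begin{proposition}\label{exceptional}
Let $Q$ be a ball of radius $R\ge h$, and let $0<\delta\le1$. There is a set $E$ with $|E|\lesssim\delta^{-6}R$ such that $\int_{E^c}|U_h(x,y)|\,dx\lesssim\delta$ for all $y\in Q$.
\end{proposition}

\begin{proof}
Let $V:=(-\Delta)^{k-1}(G_k*U_h)$, so that $U_h=-\sum_i\partial_i^2V$. By \eqref{potential}, (A) and (B), $V$ is definable in $(x,y,h)$. By \eqref{U},
\[
\|\partial_x^\alpha\partial_y^\beta V(\cdot,y)\|_{L^2([-3,3]^n)}\lesssim h^{3/2-|\alpha|-|\beta|},\qquad|\alpha|+|\beta|\le n+5 .
\]
It suffices to treat $W:=\partial_n^2V$ on the cube $[-1,1]^n$, and we may take $V$ real. Define
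\[
M(x',y):=\sup_{|x_n|\le2,\ |y'-y|\le h}\bigl(h^{-1}|V|+h|W|+h^2|\nabla_yW|\bigr)(x',x_n,y').
\]
This function is definable. Sobolev embedding at scale $h$ in $(x_n,y')$ gives $\int M^2\,dx'\lesssim1$.

Fix $(x',y)$. Arguing as for \eqref{deriv}, we have $|W|\lesssim\min(M/h,\,Mh/d^2)$, where $d$ is the distance from $x_n$ to a set of $O(1)$ points. Hence on this line, for any $\eta>0$,
\begin{equation}\label{three}
\int|W|\lesssim M,\qquad\int_{|W|\le\eta/h}|W|\lesssim(\eta M)^{1/2},\qquad|\{|W|>\eta/h\}|\lesssim h(M/\eta)^{1/2}.
\end{equation}

Let $E$ be the set of $x$ in the cube for which some $y\in Q$ satisfies $M(x',y)\le1/\delta$ and $|W(x,y)|>\delta^3/h$. For any $y\in Q$, the first two bounds in \eqref{three} give
\[
\int_{E^c}|W(x,y)|\,dx\lesssim\int_{M>1/\delta}M\,dx'+\delta\lesssim\delta .
\]

To measure $E$, select such a point $y=y(x)$ definably in $x$ and all the parameters. For fixed $x'$, the coordinates of $y(x',\cdot)$ are monotone on each of $O(1)$ intervals. So the slice of $E$ over $x'$ splits into $O(R/(\delta^4h))$ pieces, on each of which $y(x)$ varies by at most $\delta^4h/2$. Let $y_*$ be a value of $y(x)$ on one piece. Then $M(x',y_*)\le1/\delta$, and the bound on $\nabla_yW$ gives $|W(x,y_*)|>\delta^3/2h$ throughout the piece. By \eqref{three} the piece has length $O(h\delta^{-2})$. Summing over the pieces and integrating in $x'$ completes the proof.
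\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Take $\delta=(h/R)^{1/8}$. Using Cauchy--Schwarz and \eqref{U} on $E$, and Proposition \ref{exceptional} off $E$, we get
\begin{equation}\label{atom}
\Bigl\|\int_QU_h(\cdot,y)c(y)\,dy\Bigr\|_1\lesssim R^{\frac n2}\Bigl(\delta^{-3}\Bigl(\frac hR\Bigr)^{\frac{n-1}2}+\delta\Bigr)\|c\|_2\lesssim R^{\frac n2}\Bigl(\frac hR\Bigr)^{\frac18}\|c\|_2 .
\end{equation}
For a Schwartz function $f$ put $c(y,h):=h^{-s}\psi_h*\jb D^{-s}f(y)$, $0<h\le1$. The reproducing formula gives
\[
T\jb D^{-s}f=\int_0^1\int U_h(\cdot,y)\,c(y,h)\,dy\,\frac{dh}h+Tf_0,
\]
where $\|f_0\|_{W^{m,2}}\lesssim\|f\|_1$. The last term is acceptable by \eqref{order} and compact support.

By the square function characterization of $h^1$ \cite{tr}, $c$ has norm $O(\|f\|_{h^1})$ in the tent space $T^1_2$. By \cite{cms} it is therefore a sum of atoms, with coefficients of total size $O(\|f\|_{h^1})$. Each atom $c'$ is supported in $Q\times(0,R)$ for a ball $Q$ of radius $R$, and satisfies $\iint|c'|^2\,dy\,\frac{dh}h\le|Q|^{-1}$. By \eqref{atom} and Cauchy--Schwarz in $h$, each atom contributes $O(1)$ to the $L^1$ norm. This proves the Hardy space bound. The $L^p$ bound follows by complex interpolation for the family $T\jb D^{-m-z(n-1)/2}$, $0\le\operatorname{Re}z\le1$.
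\end{proof}

\section{Systems with constant coefficients}\label{systems-sec}

We now prove Theorem \ref{systems}. The lower order term destroys homogeneity, so the fundamental solution need not be tame. We show instead that it is an average over a single tame family.

Write $A(\xi)=\sum_{j=1}^N\kappa_j(\xi)P_j(\xi)$, listing the distinct eigenvalues in increasing order and padding the list with zero terms. The $\kappa_j$ and $P_j$ are semialgebraic and homogeneous of degrees $1$ and $0$, and the $P_j$ are bounded. We have $\hat u(t,\xi)=\mathcal U(\xi)\hat f(\xi)$. Iterating Duhamel's formula, with $t_0=0$ and $t_{l+1}=t$,
\[
\mathcal U=\sum_{l\ge0}(-1)^l\!\!\int\limits_{0<t_1<\dots<t_l<t}\sum_{j_0,\dots,j_l}e^{-i\sum_k(t_{k+1}-t_k)\kappa_{j_k}}\,P_{j_l}B(t_l)P_{j_{l-1}}\cdots B(t_1)P_{j_0}\,dt_1\cdots dt_l .
\]
Each phase here is of the form $\sum_j\tau_j\kappa_j$ with $\tau\in[0,t]^N$.

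Let $\pi_\iota(\xi)$ run over the $N^3$ entries of the $P_j(\xi)$. Let $\mathbb T$ be the torus of points $w$ with $|w_\iota|=1+\sup_{\xi,\iota'}|\pi_{\iota'}(\xi)|$ for all $\iota$. Each entry of the matrix product above is a polynomial in the $\pi_\iota$, which on $\mathbb T$ is bounded by $C^{l+1}\prod_k|B(t_k)|$. By Cauchy's formula it is an average over $w\in\mathbb T$, against a density with this bound, of
\[
b_w(\xi):=\prod_\iota\frac{w_\iota}{w_\iota-\pi_\iota(\xi)} .
\]
Summing in $l$, we find that every entry of $\mathcal U$ has the form
\[
\int e^{-i\sum_j\tau_j\kappa_j(\xi)}\,b_w(\xi)\,d\nu(\tau,w),\qquad\|\nu\|\le C\exp\Bigl(C\int_0^t|B|\Bigr).
\]

Let $K_{\tau,w}$ be the inverse Fourier transform of the integrand, which is uniformly bounded. Duhamel's formula also gives $|\mathcal U(\xi+i\eta)|\lesssim e^{Ct|\eta|}$. By the Paley--Wiener theorem, the kernel $\mathcal E$ of $\mathcal U(D)$ is supported in $|x|\le Ct$. Let $\zeta$ be a cutoff equal to one near this ball. Then each entry of $\mathcal E=\zeta\mathcal E$ equals $\int\zeta K_{\tau,w}\,d\nu$.

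The family $\zeta K_{\tau,w}$ is tame by Lemma \ref{osc}, with $q=n$ and $\Phi=x\cdot\omega-\sum\tau_j\kappa_j(\omega)$. It is bounded in $B^{-n/2}$ by Plancherel's theorem. Proposition \ref{factor} therefore gives
\[
\jb D^{-\frac{n-1}2}\,\mathcal U(D)f=\sum_jS_j(\mu_j*f)
\]
with finite matrix-valued measures $\mu_j$. This operator is of weak-type $(1,1)$ and bounded on $h^1$. Interpolation with the $L^2$ bound for $\mathcal U(D)$, and duality, give the $L^p$ estimates.

For Hermitian matrices of norm at most one, the $\kappa_j$ and $P_j$ are jointly semialgebraic in $(A_1,\dots,A_n,\xi)$, and $|P_j|\le1$. We may then include the $A_j$ among the parameters of the family, which gives the stated uniformity. \qed

\section{A counterexample with smooth coefficients}\label{counter-sec}

We turn to Theorem \ref{counter}. The wave will cross infinitely many thin slabs. Each slab splits it into two parts and moves them apart, and consecutive slabs use different polarizations. This is the mechanism of the Rudin--Shapiro polynomials \cite{ru}. The displacements decrease exponentially while the slabs shrink only polynomially, so the coefficients are smooth.

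Let
\[
M_k=\begin{pmatrix}1&0\\0&-1\end{pmatrix}\ \ (k\text{ odd}),\qquad M_k=\begin{pmatrix}0&1\\1&0\end{pmatrix}\ \ (k\text{ even}).
\]
For $k=nq+j$ with $q\ge0$ and $1\le j\le n$, put $a_k=c2^{-q}e_j\in\R^n$. Let $\beta_k\ge0$ be a smooth function of integral one, supported in the middle third of $(\frac1{k+1},\frac1k)$, with $\|\beta_k\|_{C^l}\le C_lk^{2l+2}$. The matrices
\[
C_j(r):=\sum_{k\ge1}(a_k)_j\,\beta_k(r)M_k
\]
are smooth, and at each $r$ at most one of them is non-zero. We fix $c>0$ so small that $|C_j|\le1/2$. Define
\[
A_n:=(I-C_n(x_n))^{-1},\qquad A_j:=C_j(x_n)\quad(j<n).
\]

Suppose that $w(X;r)$, $X\in\R^n$, solves
\[
\partial_rw+\sum_{j=1}^nC_j(r)\,\partial_{X_j}w=0,\qquad w(\cdot\,;r)=f\ \text{ for }r\le0 .
\]
Then $u(t,x):=w(x-te_n;x_n)$ solves $\partial_tu+\sum A_j\partial_ju=0$. Crossing the $k$-th slab multiplies $\hat w$ by the unitary matrix $e^{-i(a_k\cdot\xi)M_k}$.

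Fix $t>0$. Take $k_0=nq_0+1$, $r_*=1/k_0$ and $\epsilon=\sum_{k\ge k_0}|a_k|$. We choose $q_0$ so large that $r_*<t/2$, $3\epsilon<r_*$, and the $C_j$ vanish for $|r-r_*|\le6\epsilon$. Let $f$ be supported within $2\epsilon$ of $X_*=(r_*-t)e_n$. Then $w(\cdot\,;r)$ is supported within $3\epsilon+\frac12(r-r_*)_+$ of $X_*$. It follows that $u(0)=f$, and that $u(t)$ is supported in $|x_n-r_*|\le6\epsilon$. Therefore
\begin{equation}\label{product}
u(t,x)=(\Xi(D)f)(x-te_n),\qquad\Xi(\xi):=e^{-i(a_{k_0}\cdot\xi)M_{k_0}}\,e^{-i(a_{k_0+1}\cdot\xi)M_{k_0+1}}\cdots .
\end{equation}

Let $\lambda=2^q$ be large, and let $f_\lambda=\varphi(\lambda(x-X_*))$ for a fixed non-zero $\varphi\in C_c^\infty(\R^n;\mathbb C^2)$. Write $\Xi=\Xi'\Xi''$, where $\Xi'$ consists of the $J=n(q-q_0)$ factors with $k\le nq$. Each factor equals $\sum_\pm e^{\mp ia_k\cdot\xi}\Pi_k^\pm$, with $\Pi_k^\pm$ the eigenprojections of $M_k$. Eigenvectors of consecutive $M_k$ have inner product $\pm2^{-1/2}$. So the kernel of $\Xi'(D)$ consists of $2^J$ point masses, each with a coefficient of norm $2^{-(J-1)/2}\lesssim\lambda^{-n/2}$. They sit at the points $\sum\pm a_k$, which are $c/\lambda$-separated.

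The multiplier $\Xi''$ is unitary, and its kernel is supported in a ball of radius $O(1/\lambda)$. Hence $\Xi(D)^{\pm1}f_\lambda$ is a sum of $2^J$ functions with boundedly overlapping supports. Bounding each of them by the $L^1$ norm of its Fourier transform, we obtain
\begin{equation}\label{flat}
\|\partial^\alpha\,\Xi(D)^{\pm1}f_\lambda\|_\infty\le C_\alpha\lambda^{|\alpha|-n/2}.
\end{equation}

First take the datum $f_\lambda$. Then $\|u(t)\|_2=\|f_\lambda\|_2$ is comparable to $\lambda^{-n/2}$, and $\|u(t)\|_\infty\lesssim\lambda^{-n/2}$. So $\|u(t)\|_{L^{1,\infty}}$ and $\|u(t)\|_p$, $1<p\le2$, are $\gtrsim\lambda^{-n/2}$. Since $\|\jb D^sf_\lambda\|_p\lesssim\lambda^{s-n/p}$ for $1\le p\le2$, the estimates require $s\ge n/p-n/2$.

For $p>2$ take the datum $\Xi(D)^{-1}f_\lambda$, which is supported within $2\epsilon$ of $X_*$. By \eqref{flat} its $W^{s,p}$ norm is $O(\lambda^{s-n/2})$. By \eqref{product}, $\|u(t)\|_p=\|f_\lambda\|_p\gtrsim\lambda^{-n/p}$. So $s\ge n/2-n/p$, and Theorem \ref{counter} is proved. \qed

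\section{Remarks}

Theorem \ref{main} does not contain the theorems of \cite{sss} and \cite{tao}, which allow non-analytic smooth phases. It trades that freedom for the removal of every geometric hypothesis. In particular, it does not answer the question at the end of \cite{tao} about symbols with lower angular regularity.

The exponents in Theorems \ref{main} and \ref{systems} are optimal for the classes considered. An individual operator may do better, for instance if all the eigenvalues of $A(\xi)$ are linear.

Theorems \ref{systems} and \ref{counter} leave open the case of symmetric systems with non-constant real-analytic coefficients. Their fundamental solutions need not be tame, while the construction of Section \ref{counter-sec} relies on coefficients which vanish to infinite order.

\end{document}
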